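\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\bR}{\mathbf R}
\newcommand{\sP}{\mathscr P}
\newcommand{\sD}{\mathscr D}
\newcommand{\sK}{\mathscr K}
\newcommand{\sQ}{\mathscr Q}
\newcommand{\sG}{\mathscr G}
\newcommand{\sE}{\mathscr E}
\newcommand{\Qf}{\mathsf Q}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\CE}{\mathrm{CE}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Cob}{\mathrm{Cob}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\Em}{\mathrm{Em}}
\newcommand{\Mp}{\mathrm{Mp}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\fib}{fib}

\begin{document}

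\title{Manifold calculus in codimension zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Taylor tower of manifold calculus is a tower of homotopy sheafifications. For the concordances and the diffeomorphisms of a compact manifold it fails to converge. We determine the error in all degrees and in every dimension $d\geq 13$, odd or even. For concordances it is an infinite loop space which does not depend on $d$, and at each prime it is given by the fibre of the cyclotomic trace for the integral group ring of the fundamental group. For diffeomorphisms it is a hermitian analogue, which also involves quadratic $L$-theory. In particular, the tower for concordances does converge at chromatic heights two and above.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a compact connected smooth $d$-manifold with fundamental group $\pi$. Manifold calculus \cite{W99} attaches to a presheaf $F$ on $M$ a tower of approximations $T_kF$. Boavida de Brito and Weiss \cite{BW} identified these with the homotopy sheafifications of $F$ for the topologies of $k$-covers. For embeddings, they deduced that the limit is a derived space of module maps over the framed little discs operad. In handle codimension at least three that limit is the space of embeddings itself. In codimension zero it is not, and the aim of this paper is to find out what sheafification loses.

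There are two basic cases. For an open set $O\supset\partial M$, let $\Emb_\partial(O,M)$ be the space of embeddings and $\CE(O,M)$ the space of concordance embeddings $O\times I\to M\times I$, both relative to $\partial M$. At $O=M$ these are the diffeomorphism group and the concordance group. The error terms are the homotopy fibres at the identity,
\begin{align*}
\sE^{C}(M)&=\fib\bigl(C(M)\to T_\infty\CE(M,M)\bigr),\\
\sE^{\Diff}(M)&=\fib\bigl(\Diff_\partial(M)\to T_\infty\Emb_\partial(M,M)\bigr).
\end{align*}

Choose a closed $4$-manifold $B$ and a $2$-connected embedding of $B\times D^{d-4}$ in the interior of $M$ (see section \ref{sec:error}). Put $\tau=TB\oplus\RR^{d-4}$. For a finite disjoint union $U$ of open discs in $B$, write $B_U=B\smallsetminus U$. Let $A(B_U)$ be the $K$-theory of finite parametrised spectra on $B_U$, and let $\GW(B_U,\tau)$ be the Grothendieck--Witt spectrum of $\tau$-twisted quadratic forms on them. Both are presheaves in $U$, and we form the homotopy limits
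\[
\mathbf A=\lim_U A(B_U),\qquad \mathbf G=\lim_U\GW(B_U,\tau).
\]
Finally, let $K^{\mathrm{inv}}(R)$ be the fibre of the cyclotomic trace $K(R)\to TC(R)$, with $K(R)$ formed from finitely generated free modules.

\begin{thm}\label{thmC}
If $d\geq13$, then $\sE^C(M)\simeq\Omega^{\infty+2}\mathbf A$. For every prime $p$,
\[
\mathbf A^\wedge_p\simeq K^{\mathrm{inv}}(\ZZ\pi)^\wedge_p .
\]
\end{thm}

Thus sheafification loses exactly what the trace loses. There is no stable range in this statement, and the answer is the same for $M$ as for $M\times I$.

\begin{thm}\label{thmD}
If $d\geq13$, then $\sE^{\Diff}(M)\simeq\Omega^{\infty+2}\mathbf G$. For every odd prime $p$,
\[
\mathbf G^\wedge_p\simeq \bigl(K^{\mathrm{inv}}(\ZZ\pi)^\wedge_p\bigr)_{hC_2}\vee\Sigma^{-d}L^q(\ZZ\pi,w_1)^\wedge_p ,
\]
where the involution is induced on $\mathbf A$ by $\tau$-twisted duality.
\end{thm}

\begin{cor}\label{cor:chrom}
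Let $d\geq13$ and $h\geq2$. The map $C(M)\to T_\infty\CE(M,M)$ is an isomorphism on $v_h$-periodic homotopy groups at every prime. The same holds for $\Diff_\partial(M)\to T_\infty\Emb_\partial(M,M)$ at odd primes.
\end{cor}

The bound $13$ is probably not optimal. At the prime $2$ we describe $\mathbf G$ only as the limit above.

The closest earlier work is that of Krannich and Kupers \cite{KK}; see also the survey \cite{K25}. The space $\sE^{\Diff}(M)$ is the loop space of their Disc-structure space. They show that it depends only on $d$ and the tangential $2$-type when $d\geq5$, that it is an infinite loop space when $d\geq 8$, and that it is non-trivial for spin manifolds with $d\geq5$. They also record the equivalence $\sE^{\Diff}(D^d)\simeq\Omega^{d+2}(\mathrm{Aut}(E_d)/\mathrm{Top}(d))$, so Theorem \ref{thmD} computes this space as well. The appearance of $A$-theory and its hermitian version is modelled on the work of Waldhausen and of Weiss and Williams \cite{WW}, which describes automorphisms of manifolds in the concordance stable range.

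The proof compares parametrised surgery with embedding calculus by forgetting part of a boundary. That idea is due to Weiss \cite{W21}, and was developed by Kupers \cite{K19} and by Krannich and Randal-Williams \cite{KRW}. These authors use stable moduli spaces of manifolds, which are sensitive to the parity of the dimension. We use cobordism categories instead, where the surgery theorems of Galatius and Randal-Williams \cite{GRW} and their algebraic counterpart, due to Hebestreit and Steimle \cite{HS}, hold in all dimensions. The geometric and the algebraic category have different classifying spaces. A vanishing theorem (Theorem \ref{thm:vanish}) shows that the relevant difference disappears in the limit over $U$, so we never have to compute it.

\subsection*{Outline of the paper}
Section \ref{sec:error} writes the error terms as limits over $U$, and section \ref{sec:limits} gives criteria for such limits to vanish. Section \ref{sec:cob} introduces a cobordism category of open manifolds, and section \ref{sec:forms} compares it with a category of quadratic forms. This settles the case of diffeomorphisms. Concordances follow in section \ref{sec:conc}, and the trace enters in section \ref{sec:trace}. The appendix contains some lemmas on orthogonal calculus.

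\subsection*{Conventions}
Limits, colimits and fibres are homotopical. A space or spectrum is $c$-connective if it is $(c-1)$-connected. Moduli spaces are the realisations of simplicial groupoids of smooth, locally trivial families. Corners are straightened when convenient. We assume $d\geq13$ throughout, and use three standard results repeatedly.
\begin{enumerate}
\item[(C)] If $O$ is built from a collar of its boundary with handles of codimension at least three, then the Taylor towers for embeddings and for concordance embeddings of $O$ converge \cite{G90,GK,GW}.
\item[(H)] A cobordism of dimension $e$ which is $r$-connected relative to one end, with $r\leq e-4$, has a handle decomposition on that end with no handles of index $\leq r$ \cite{Wall}.
\item[(S)] A space is the colimit of a poset-shaped diagram of open subsets if, for every point, the indices of the subsets containing it form a cofiltered poset \cite[A.3.1]{HA}.
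\end{enumerate}

\section{The error term}\label{sec:error}

To find $B$, thicken the $2$-skeleton of $M$ to a $5$-dimensional $2$-handlebody $H$ with the same stable tangent bundle. Immersion theory and general position embed $H\times D^{d-5}$ in $M$. Take $B=\partial H$; the inclusion $B\to H$ is $2$-connected.

Let $\sP$ be the poset of interiors of finite disjoint unions of smooth closed discs in $B$, with $U<U'$ if $\overline U\subset U'$. The maps $B_U\to B$ are $3$-connected.

\begin{prop}\label{prop:error}
There are equivalences
\[
\sE^{\Diff}(M)\simeq\lim_{U\in\sP}\Diff_\partial(B_U\times D^{d-4}),\qquad
\sE^{C}(M)\simeq\lim_{U\in\sP}C(B_U\times D^{d-4}).
\]
\end{prop}

\begin{proof}
Let $F$ be either of the two presheaves, and put $O_U=M\smallsetminus(B_U\times D^{d-4})$. The complement of $B\times D^{d-4}$ is $2$-connected relative to $B\times S^{d-5}$. By (H) it is built on $\partial M$ with handles of index $\leq d-3$. The set $O_U$ is obtained from it by adding $(d-4)$-handles. So $F(O_U)\simeq T_\infty F(O_U)$ by (C).

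By (S), $\colim_U\Conf_i(O_U)\simeq\Conf_i(M)$ for every $i$. As in the proof of the sheaf property in \cite[\S5, \S9]{BW}, this implies $T_kF(M)\simeq\lim_UT_kF(O_U)$. Hence the error term is the limit of the fibres of $F(M)\to F(O_U)$. Isotopy extension identifies these fibres.
\end{proof}

\section{Limits over punctures}\label{sec:limits}

All functors on $\sP^{op}$ below take isotopy equivalences to equivalences. Such a functor extends by exhaustion to arbitrary finite disjoint unions of open discs. It therefore factors through the $\infty$-category $\sD$ of discs in $B$, which is the localisation at the isotopy equivalences \cite[2.19]{AF}. We call $F$ \emph{negligible} if $\lim F$ is contractible. Negligible functors are closed under limits and extensions.

Write $F^{(n)}$ for the limit over the subcategory $\sD_n$ of at most $n$ discs, so that $\lim F=\lim_nF^{(n)}$. If $F$ takes values in spectra, then $F^{(n)}$ is a finite extension of spectra of sections over finite complexes \cite{W99}. Hence $F\mapsto F^{(n)}$ preserves colimits, and it lowers connectivity by an amount depending only on $n$.

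\subsection{Adding punctures in families}
Let $\sQ$ be either a closed manifold, viewed as an $\infty$-groupoid, or a finite power of the topological poset of non-zero subspaces of a Euclidean space. Suppose given subsets $S(q)\subset B$ of at most $k$ points, for $q\in\sQ$, such that each
\[
\sQ_{U'}=\{q: S(q)\subset U'\}
\]
is open and upward closed. Let $\mathscr I$ be the poset of pairs $U\leq U'$ in $\sP$ with at most $n$ and $n+k$ components respectively.

\begin{lem}\label{lem:descent}
For a functor $F$ on $\sD^{op}\times\sQ$, the restriction map
\[
\lim_{\sD_n^{op}\times\sQ}F\longrightarrow\lim_{(U,U')\in\mathscr I}\ \lim_{q\in\sQ_{U'}}F(U,q)
\]
is an equivalence.
\end{lem}

\begin{proof}
The inclusion $\sQ_{U'}\to\sQ$ is a left fibration of $\infty$-categories. Let $w_{U'}$ be the functor classifying it. The target is the limit of $F$ weighted by $\colim_{\mathscr I}\sD(-,U)\times w_{U'}$. The value of this weight at a union of $i\leq n$ discs and an object $q$ is a fibre of the map of spaces
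\[
\colim_{\mathscr I}\ \Conf_i(U)\times\sQ_{U'}\longrightarrow\Conf_i(B)\times\sQ .
\]
For a configuration $c$, the pairs with $c\subset U$ and $S(q)\subset U'$ form a cofiltered poset: they can be refined by small discs about $c$ and about $c\cup S(q)$. So the map is an equivalence by (S), and the weight is contractible.
\end{proof}

\begin{prop}\label{prop:located}
Let $F$ take values in spectra with an action of a subgroup $\Gamma\leq\Sigma_k$. If the projection $F(U)\wedge(B_U^k)_+\to F(U)$ has a natural equivariant section, then $F_{h\Gamma}$ is negligible.
\end{prop}

\begin{proof}
Take $\sQ=B^k$, with $S(q)$ the set of coordinates of $q$. For $U\leq U'$ the composite
\[
F(U')\to F(U')\wedge(B_{U'}^k)_+\to F(U)\wedge B^k/(B^k\smallsetminus U'^k)
\]
is canonically null. By Atiyah duality its target is $\lim_{q\in\sQ_{U'}}F(U)\wedge S^{T_q\sQ}$. Lemma \ref{lem:descent} now shows that the induced map $F^{(n+k)}\to F^{(n)}\wedge B^k_+$ is equivariantly null. Collapsing $B^k$ to a point, so is the projection $F^{(n+k)}\to F^{(n)}$. Pass to orbits and then to the limit.
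\end{proof}

The proposition applies, with $k=1$, to the homology of $B_U$ with coefficients in a parametrised spectrum depending on $U$. By Poincar\'e duality it also applies to sections vanishing on $\partial B_U$.

\subsection{The vanishing theorem}
We write $P_jF$ for the $j$th approximation in orthogonal calculus \cite{W95}, and $\Theta_jF$ for the $j$th coefficient spectrum. Thus the $j$th layer is $(\Theta_jF\wedge S^{\RR^j\otimes V})_{hO(j)}$, or its infinite loop space.

\begin{defn}
A functor $F$ from Euclidean spaces to pointed spaces or spectra is \emph{convergent} if $P_0F\simeq *$ and $\lim_j\fib(F(V)\to P_jF(V))\simeq *$ for all $V$. It is \emph{tame} if, in addition, its values are connected and $\Theta_jF$ is $j$-connective for all $j\geq1$.
\end{defn}

Let $\sK$ be the topological category of pairs $(U,V)$, with $U\in\sP$ and $V$ a Euclidean space. A morphism $(U,V)\to(U_1,V_1)$ requires $U_1\leq U$, and consists of a smooth map from $B_U$ to the space of linear isometries $V\to V_1$. Allowing all linear injections gives an equivalent $\infty$-category.

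\begin{thm}\label{thm:vanish}
Let $F$ be a functor from $\sK$ to spectra. If $F(U,-)$ is tame for every $U$, then $F(-,0)$ is negligible.
\end{thm}

\begin{proof}
The approximations $P_j$ are built from direct sums in $V$, so $P_jF$ is again a functor on $\sK$. As $F=\lim_jP_jF$, we may assume that $F$ is polynomial of degree $\leq j$ in $V$. Note that $F(U,\RR^N)$ is $N$-connective.

Fix $N$ and put $r=2N+8$. Let $\sQ$ be the poset of $r$-tuples of non-zero subspaces of $\RR^{j+1}$, and let $V_q\subset\RR^{r(j+1)}$ be the sum of the tuple $q$. Applying the definition of a polynomial functor $r$ times gives
\[
F(U,0)\simeq\lim_{q\in\sQ}F(U,V_q).
\]
Choose a generic smooth map $\rho\colon B\to\mathrm{Hom}(\RR^N,\RR^{r(j+1)})$. Let $S(q)$ be the set of $x\in B$ for which the orthogonal projection of $\rho(x)$ to $V_q$ is not injective. The sets $\sQ_{U'}$ are open and upward closed.

Since $\dim V_q\geq r$, non-injectivity has codimension at least $r-N+1$. For fixed $q$, the existence of $k+1$ points in $S(q)$ therefore has codimension at least $(k+1)(r-N-3)>(k+1)r/2$. But $\dim\sQ\leq r(j+1)^2/4$. By multijet transversality, every $S(q)$ has at most $k=(j+1)^2$ points. This bound is independent of $N$.

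For $q\in\sQ_{U'}$, consider the maps $s\colon B_{U'}\to\mathrm{Hom}(\RR^N,V_q)$ with
\[
\langle s(x)u,\rho(x)u\rangle>0\qquad\text{for all }x\in B_{U'},\ u\neq0 .
\]
They form a convex set, which contains the projection of $\rho$. The condition is preserved by enlarging $q$ or $U'$. Each $s$ is a morphism $(U',\RR^N)\to(U',V_q)$ in $\sK$. So the topological poset of pairs $(q,s)$ is equivalent to $\sQ_{U'}$, and it gives maps
\[
F(U',\RR^N)\longrightarrow\lim_{q\in\sQ_{U'}}F(U,V_q),
\]
natural in $(U,U')$ and compatible with the maps from $F(U',0)$. By Lemma \ref{lem:descent}, the projection $F(-,0)^{(n+k)}\to F(-,0)^{(n)}$ factors through $F(-,\RR^N)^{(n+k)}$. The connectivity of that spectrum tends to infinity with $N$. So the projection is zero on homotopy groups for every $n$, and the limit vanishes.
\end{proof}

\begin{cor}\label{cor:vanish}
Let $H_\bullet(U,V)\to H'_\bullet(U)$ be a natural map of pointed simplicial spaces on $\sK$. Suppose that the fibre $Z_y(V)$ over each $y\in H'_p(U)$ is simply connected, and is tame for some base point in $Z_y(0)$. Then
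\[
\lim_U\Omega|H_\bullet(U,0)|\longrightarrow\lim_U\Omega|H'_\bullet(U)|
\]
is an equivalence.
\end{cor}

\begin{proof}
Let $Z(U,V)$ be the fibre of $|H_\bullet|\to|H'_\bullet|$ over the base point. It is simply connected, because the map is levelwise $2$-connected. Colimits of spaces are universal, so
\[
Z(U,V)\simeq\colim_{[p]}\ \colim_{y\in H'_p\times_{|H'|}*}Z_y(V).
\]
The same colimit of points is contractible. Hence $\Sigma^\infty Z$ is a colimit of the functors $\fib(\Sigma^\infty_+Z_y\to\mathbb S)\simeq\Sigma^\infty Z_y$, and it is tame by Lemma \ref{lem:tame}(d),(e).

The Goodwillie tower of the identity converges at $Z$. Its $i$th layer is the infinite loop space of $(\partial_i\wedge(\Sigma^\infty Z)^{\wedge i})_{h\Sigma_i}$, where $\partial_i$ is $(1-i)$-connective \cite{G03,Jo}. This spectrum is a desuspension of a tame functor, so it is negligible at $V=0$ by Theorem \ref{thm:vanish}. Hence $Z(-,0)$ is negligible.
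\end{proof}

\section{Cobordisms of open manifolds}\label{sec:cob}

Fix $m$ with $2\leq m\leq(d-1)/2$. Put
\[
R=B_U\times D^{d-6}\times[0,\infty),\qquad \bR=R\times V\times\RR .
\]
We call the last coordinate $t$. For $V=0$ the manifold $\bR$ has dimension $d$ and tangent bundle $\tau$.

\begin{defn}
A \emph{$p$-chain} over $(U,V)$ consists of numbers $t_0\leq\dots\leq t_p$, a manifold $W$, and a local diffeomorphism $j\colon W\to\bR$ which is a diffeomorphism on boundaries. Write $W_J$ for the part of $W$ with $t\in J$. We require $j$ to be a product with an interval near each $W_{t_i}$, and we retain only the germ along $W_{[t_0,t_p]}$. The \emph{walls} $W_{t_i}$ and the \emph{slabs} $W_{[t_i,t_{i+1}]}$ are the \emph{pieces} of the chain.

A chain over $(U,0)$ is \emph{admissible} if every piece maps to $B_U$ by an $m$-connected map, and the germ of $W_{[t_0,t_p]}$ at infinity is diffeomorphic to that of $R\times[t_0,t_p]$, relative to $\partial W$ and preserving walls.
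\end{defn}

Let $E_p(U)$ be the moduli space of admissible $p$-chains. Let $G_p(U,V)$ be the union of those components of the moduli space of chains over $(U,V)$ which contain $W\times V$ for an admissible $W$. These are simplicial spaces, pointed by $W=\bR$, and $G_\bullet(U,0)=E_\bullet(U)$.

A morphism $s\colon(U,V)\to(U_1,V_1)$ in $\sK$ acts on chains as follows. Pull $W$ back along the fibrewise orthogonal projection $B_U\times V_1\to B_U\times V$ adjoint to $s$. Then glue on the standard chain over the rest of $B_{U_1}$. This makes $G_\bullet$ a functor on $\sK$.

Let $\sG_p$ be the simplicial group of germs at infinity of diffeomorphisms of $R\times[t_0,t_p]$ which fix $\partial R\times[t_0,t_p]$ and preserve the walls. Taking the germ at infinity gives a map $E_\bullet\to B\sG_\bullet$. Its fibre $X_\bullet$ classifies admissible chains whose end is identified with the standard one. Each $B\sG_p$ is connected, so
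\begin{equation}\label{eq:weiss}
|X_\bullet(U)|\longrightarrow|E_\bullet(U)|\longrightarrow|B\sG_\bullet(U)|
\end{equation}
is a fibre sequence \cite[5.5.6.17]{HA}.

\begin{lem}\label{lem:ends}
There is a natural equivalence $\Omega^2|B\sG_\bullet|\simeq\sG_\partial$, where $\sG_\partial\subset\sG_1$ is the subgroup fixing both walls. Moreover $\Omega\sG_\partial\simeq\Diff_\partial(B_U\times D^{d-4})$.
\end{lem}

\begin{proof}
The restrictions $\sG_1\to\sG_0$ are split surjective fibrations, so $B\sG_\bullet$ is a Segal space. Its morphisms are represented by mapping cylinders, and so are invertible. Therefore $\Omega|B\sG_\bullet|$ is the fibre of $B\sG_1\to B\sG_0\times B\sG_0$, whose loop space is $\sG_\partial$.

The group $\Diff_\partial(R\times[0,1])$ is contractible, by pushing supports to infinity. It maps to $\sG_\partial$ by a fibration. The fibre is the group of compactly supported diffeomorphisms, which is equivalent to $\Diff_\partial(B_U\times D^{d-4})$.
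\end{proof}

We recall the surgery theorem of \cite[2.17, 3.1, 4.1]{GRW}. Let $\theta\colon B'\to BO(d)$ be a tangential structure, with $B'$ a finite complex, and let $L$ be a compact $(d-1)$-dimensional $\theta$-manifold. Consider the cobordism category whose objects contain $L$ and whose morphisms contain the cylinder on $L$. Restrict to objects which map to $B'$ injectively on $\pi_i$ for $i\leq l$, and to morphisms which are $\kappa$-connected relative to their outgoing end. Assume
\[
2\kappa\leq d-2,\qquad 2(l+1)<d,\qquad l\leq\kappa,\qquad l\leq d-\kappa-2 .
\]
Assume also that $L\to B'$ is $(l+1)$-connected and that $L$ has handles of index $<d-\kappa-1$ only. Then this category has the same classifying space as the full cobordism category, namely $\Omega^{\infty-1}MT\theta$ \cite{GMTW}.

\begin{prop}\label{prop:X}
The functor $|X_\bullet(U)|$ is negligible. Consequently
\[
\lim_U\Omega|E_\bullet(U)|\simeq\lim_U\Omega|B\sG_\bullet(U)|,\qquad
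\lim_U\Omega^3|E_\bullet(U)|\simeq\sE^{\Diff}(M).
\]
\end{prop}

\begin{proof}
Let $\theta$ be given by the bundle $\tau$ on $B_U$. The end structure compactifies each piece by a face at infinity, which we call the top. All pieces are connected and non-compact. By the Smale--Hirsch--Phillips theorem we may therefore replace $j$ by its derivative. So $X_\bullet$ is the nerve of a category of compact $\theta$-cobordisms with cylindrical sides, where the $\theta$-structure is standard on the sides except on the top.

On an object this structure is desuspended: it respects the $t$-direction. Let $X'$ be the category in which this is not required. The functor $X\to X'$ is fully faithful. It is also essentially surjective, since an object has homotopy dimension less than $d-1$ relative to its fixed boundary. Hence $|X|\simeq|X'|$.

Restriction to the top gives a functor from $X'$ to the $\infty$-groupoid $\Lambda(U)$ of $\theta$-structures on $B_U\times D^{d-6}$ which are standard on the boundary. Since the target is a groupoid, the fibre of $|X'|\to\Lambda$ is the classifying space of the fibre category. In that category the structure is standard on all sides.

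Close up its objects with $L=B_U\times D^{d-5}$. The pair $(L,\partial L)$ is $(d-6)$-connected and $d-6\geq m$, so this does not affect $m$-connectivity over $B_U$. As $L\to B_U$ is an equivalence, we obtain exactly the category recalled above, with $\kappa=l=m-1$. All its hypotheses hold. Thus there is a fibre sequence
\[
\Omega^{\infty-1}B_U^{-\tau}\longrightarrow|X_\bullet(U)|\longrightarrow\Lambda(U).
\]
The fibre is identified by the Pontryagin--Thom construction. We normalise it by subtracting the construction for the standard cylinder. It is then unchanged by gluing on standard pieces, so the sequence is natural in $U$.

The fibre is negligible by Proposition \ref{prop:located}. The base is the space of sections over $B_U$, trivial on $\partial B_U$, of a bundle of $(d-6)$-fold loop spaces. The fibrewise Postnikov tower writes it as the limit of a tower whose layers are spaces of such sections of Eilenberg--Mac\,Lane spectra. These too are negligible by Proposition \ref{prop:located}.

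The last two claims follow from \eqref{eq:weiss}, Lemma \ref{lem:ends} and Proposition \ref{prop:error}.
\end{proof}

\section{Quadratic forms}\label{sec:forms}

In this section $m=\lfloor(d-1)/2\rfloor\geq6$.

\subsection{The form of a chain}
Let $\sigma$ be the sign representation of $C_2$ and $\Delta$ the diagonal of $B_U$. For a finite parametrised spectrum $X$ on $B_U$, put
\[
\mathbf D_V=\Delta_!S^{(\tau\oplus V)\otimes\sigma},\qquad \Qf_V(X)=\hom(X\boxtimes X,\mathbf D_V)_{hC_2}.
\]
The functor $\Qf_0$ is a quadratic Poincar\'e structure \cite[\S4.4]{CI}, whose duality takes a $0$-cell to a $d$-cell. It defines $\GW(B_U,\tau)$.

Let $\Cob(U)$ be the algebraic cobordism category of \cite{CII}, so that $|\Cob(U)|\simeq\Omega^{\infty-1}\GW(B_U,\tau)$. A $p$-simplex of its nerve is a diagram of spectra $X_J$, contravariant in the intervals $J\subset[p]$ and with cartesian squares, together with compatible non-degenerate forms in $\Omega^\infty\Sigma\Qf_0(X_J)$.

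Let $W$ be a chain and $J=[t_a,t_b]$. Let $X_J$ be the fibrewise suspension spectrum of the pair $(W,\partial W\cup(W\smallsetminus W_J))$. For $a=b$ this is the suspension of the wall modulo its boundary. The set of double points
\[
D_J=\{(x,y)\in W_J^2: x\neq y,\ j(x)=j(y)\}
\]
is closed in $W^2$. It misses the diagonal $\Delta_W$. It also misses the set $N_J$ of pairs with a coordinate in $\partial W$ or outside $W_J$. So there are equivariant maps of pairs over $B_U^2$,
\begin{equation}\label{eq:form}
\begin{aligned}
(W^2,\Delta_W\cup N_J)\longrightarrow(W^2,W^2\smallsetminus D_J)
&\longleftarrow\bigl(W^2\smallsetminus\Delta_W,\,W^2\smallsetminus(\Delta_W\cup D_J)\bigr)\\
&\longrightarrow(\bR^2,\bR^2\smallsetminus\Delta_J).
\end{aligned}
\end{equation}
Here $\Delta_J$ is the part of the diagonal of $\bR$ over $J$, and the backward map is an excision.

The last pair has suspension spectrum $\Sigma\mathbf D_V$, independently of $J$. The first is equivalent to a finite free $C_2$-complex. So the norm map lifts the resulting equivariant stable map canonically to the homotopy orbits. Forgetting $\Delta_W$, we obtain
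\[
q_J\in\Omega^\infty\Sigma\Qf_V(X_J),
\]
compatibly with inclusions of intervals.

By excision, the bilinear form of $q_J$ is the intersection form of $\bR$ pulled back along $j$, minus the intersection form of $W$. On the kernel of $j$ only the second term remains. For an admissible chain the top of each piece is homotopy equivalent to $B_U$, so Poincar\'e--Lefschetz duality shows that the forms are non-degenerate.

The pieces of a chain form a sequence of cospans of retractive spaces over $B_U$, and this sequence determines the $X_J$. Consider the moduli space of such sequences together with compatible forms in $\Omega^\infty\Sigma\Qf_V(X_J)$. Let $Y_p(U,V)$ be the union of the components reached from $G_p(U,V)$. We have constructed simplicial maps
\[
G_\bullet(U,V)\to Y_\bullet(U,V),\qquad Y_\bullet(U,0)\to\Cob_\bullet(U).
\]
They are natural on $\sK$. Indeed, a morphism in $\sK$ embeds a chain in its image as a zero section, over an embedding of the manifolds $\bR$. This gives a strictly commutative map between the two diagrams \eqref{eq:form}.

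\subsection{Embeddings and isometries}
Let $N'$ be a piece of an admissible chain, of dimension $e\in\{d-1,d\}$. Put $h=e-m$, so that $h\leq m+2$. The piece is $(m-1)$-connected relative to its top. By (H), it is obtained from $\partial N'$ by attaching handles of index $\leq h$ and an open collar. Let $N$ be any manifold over the same piece of $\bR$ which agrees with $N'$ near the boundary and has such a handle decomposition.

Let $\Em_V(N,N')$ be the space of embeddings $N\times V\to N'\times V$, together with a regular homotopy making them commute with the maps to $\bR$. Both are taken relative to the boundary.

Let $f\colon N\to N'$ be a map over $B_U$ relative to the boundary. The form of $N$ and the pullback of the form of $N'$ agree on any walls contained in $\partial N$. So they have a difference $\delta(f)\in\Omega^\infty\Qf_V(N)$. Here $\Qf_V(N)$ means $\Qf_V$ of the pair $(N,\partial N)$, with $\tau$ replaced by its $e$-dimensional summand if $N$ is a wall. The point $\delta(f)$ is the difference of the classes given by \eqref{eq:form} without the support condition $J$. Let $\Mp_V(N,N')$ be the space of maps $f$ with a nullhomotopy of $\delta(f)$.

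\begin{prop}\label{prop:estimate}
The natural map $\Em_V(N,N')\to\Mp_V(N,N')$ is $(1+\dim V)$-connected. For $N=N'$, its fibre at the identity is a convergent functor of $V$, with $(j-1)$-connective $j$th coefficient.
\end{prop}

\begin{proof}
Put $v=\dim V$. We use manifold calculus on the open sets of $N$ containing $\partial N$. The tower of $\Em_V$ converges by (C). Since $TN'$ is pulled back from $\bR$, its first stage is the space of maps $f$.

The $k$th layer is a space of sections over a finite CW pair of dimension $\leq kh$ \cite{W99,GW}. The fibre $\Phi_k(V)$ is the total fibre of the cube of configuration spaces of subsets of $k$ points in $N'\times V$. Removing a point from a connected open manifold wedges on a sphere. Forgetting the last point therefore identifies $\Phi_k(V)$ with the total fibre of the $(k-1)$-cube of collapse maps
\[
S\longmapsto\bigvee\nolimits_S S^{e-1}\wedge\Omega N'_+\wedge S^V ,
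\]
naturally in $V$. Apply the Goodwillie tower of the identity to this cube. Its $j$th layer is homogeneous of degree $j$ in $V$, and contributes nothing if $j<k-1$. By Lemma \ref{lem:tame}(a),(b), the functor $\Phi_k$ is convergent. Its coefficient $\Theta_j\Phi_k$ vanishes for $j<k-1$ and is $(j(e-2)+1)$-connective.

It follows that $\Theta_j$ of any layer of $\Em_V$ has connectivity at least
\[
j(e-2)+1-(j+1)h\ \geq\ j(m-2)-m-1 ,
\]
which is at least $j-1$ for $j\geq2$. Similarly, the $k$th layer itself is $((k-1)(e+v-2)+1-kh)$-connective. In particular $\Em_V\to T_2\Em_V$ is $(1+2v)$-connected.

Next we treat the quadratic stage. Define $\Qf'_V(N)$ like $\Qf_V(N)$, but relative to the diagonal of $N^2$ as well. By construction $\delta(f)$ lifts to it, and we let $\Mp'_V$ be the corresponding space of nullhomotopies. The cofibre of $\Qf'_V(N)\to\Qf_V(N)$ is $(e+v-h)$-connective. Hence $\Mp'_V\to\Mp_V$ is $(m+v-2)$-connected.

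As a presheaf on $N$, the space $\Mp'_V$ is polynomial of degree $\leq2$, and it has the same first stage as $\Em_V$. The map on second layers is determined by its effect on two discs. There $-\delta(f)$ is the image of a pair of points of $N'$ in the Thom spectrum of the diagonal. Moving the pair off the diagonal gives a nullhomotopy. So, up to sign and translation, the map of fibres is
\[
\Phi_2(V)\simeq S^{e+v-1}\wedge\Omega N'_+\longrightarrow\Omega^\infty\Sigma^\infty\bigl(S^{e+v-1}\wedge(\Omega B_U)_+\bigr).
\]
This is $(e+v+m-2)$-connected, because $N'\to B_U$ is $m$-connected. Taking sections loses at most $2h$. So $T_2\Em_V\to\Mp'_V$ is $(m+v-4)$-connected, and the first claim follows.

For $N=N'$, the fibre in question is the fibre of
\[
\fib(\Em_V\to T_1\Em_V)\longrightarrow\Omega^{\infty+1}\Qf_V(N).
\]
The source is convergent by Lemma \ref{lem:tame}(a),(b), and the target is homogeneous of degree one. The coefficients with $j\geq2$ were estimated above. The first coefficient is connective by the first claim.
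\end{proof}

\begin{prop}\label{prop:step1}
The map $\lim_U\Omega|E_\bullet(U)|\to\lim_U\Omega|Y_\bullet(U,0)|$ is an equivalence.
\end{prop}

\begin{proof}
A path in $G_p(U,V)$ amounts to a diffeomorphism of chains and a regular homotopy. We may choose these first on the walls, and then on the slabs relative to their boundaries.

On each piece, diffeomorphisms may be replaced by embeddings which are homotopy equivalences. Indeed, for such an embedding the complement of a compact core of the source is an $h$-cobordism followed by an open collar. It is therefore itself an open collar, and the diffeomorphisms of an open collar fixing its boundary form a contractible group.

So the path spaces of $G_p$ are iterated extensions of the spaces $\Em_V$, restricted to homotopy equivalences. Those of $Y_p$ are the corresponding extensions of the spaces $\Mp_V$. By Proposition \ref{prop:estimate} and Lemma \ref{lem:tame}(a),(c), the fibres of $G_p(U,V)\to Y_p(U,V)$ over points of $Y_p(U,0)$ are simply connected and tame. Now apply Corollary \ref{cor:vanish} to
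\[
G_\bullet(U,V)\times_{Y_\bullet(U,V)}Y_\bullet(U,0)\longrightarrow Y_\bullet(U,0).\qedhere
\]
\end{proof}

\subsection{From spaces to spectra}
Let $I_p(U)\subset\Cob_p(U)$ be the union of the components reached from $E_p(U)$.

\begin{prop}\label{prop:step2}
The map $\lim_U\Omega|Y_\bullet(U,0)|\to\lim_U\Omega|I_\bullet(U)|$ is an equivalence.
\end{prop}

\begin{proof}
Consider sequences of cospans of retractive spaces, with forms on the $V$-fold desuspensions of their spectra $X_J$. A morphism $s$ in $\sK$ acts on them by fibrewise suspension with the bundle $s^\perp$, followed by pushforward. Let $H_\bullet(U,V)$ consist of the components reached from $Y_\bullet(U,0)$. Then $H_\bullet(U,0)=Y_\bullet(U,0)$, and there is a natural map $H_\bullet(U,V)\to I_\bullet(U)$.

On path spaces, and one piece $N$ at a time, this map is obtained by taking sections over $(N,\partial N)$ of the maps
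\[
\Omega^V\Sigma^VF\to\Omega^\infty\Sigma^\infty F .
\]
Here $F$ is a fibre of a piece over $B_U$, so it is $m$-connective. These maps are $(2m+\dim V-1)$-connected, and $(N,\partial N)$ has dimension at most $m+2$. So the fibres of $H_p\to I_p$ are simply connected.

The Goodwillie tower of the identity filters the fibre of $\Omega^V\Sigma^VF\to\Omega^\infty\Sigma^\infty F$ with layers
\[
\Omega^\infty\bigl(\partial_{j+1}\wedge F^{\wedge(j+1)}\wedge S^{\RR^j\otimes V}\bigr)_{h\Sigma_{j+1}},\qquad j\geq1,
\]
where $\RR^j$ is the standard representation. The $j$th layer is homogeneous of degree $j$. After taking sections, its coefficient has connectivity at least $(j+1)m-j-(m+2)\geq j-1$. By Lemma \ref{lem:tame}(a)--(c) the fibres of $H_p\to I_p$ are tame. Apply Corollary \ref{cor:vanish}.
\end{proof}

\subsection{Realisation}
Let $\Cob^{m,m+1}\subset\Cob$ be the subcategory of $(m+1)$-connective objects and of those cobordisms $X_0\leftarrow X_{01}\to X_1$ for which $X_{01}\to X_0$ has $m$-connective fibre. It contains $I_\bullet$.

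The theorem on parametrised algebraic surgery in \cite[\S1.3]{HS} says that $|\Cob^{a,b}|\simeq|\Cob|$ for a quadratic Poincar\'e category of dimension $d$ with an exhaustive weight structure, provided that $2a\leq d+1$, $2b\leq d+1$ and $b\leq a+1$. It applies here to the weight structure given by cells, with $(a,b)=(m,m+1)$.

\begin{prop}\label{prop:real}
The simplicial space $I_\bullet$ is the nerve of a union of components of $\Cob^{m,m+1}$.
\end{prop}

\begin{proof}
Admissible chains can be concatenated. So it suffices to show that every morphism of $\Cob^{m,m+1}$ starting at the image of a wall $N'$ is realised by an admissible slab starting at $N'$. Morphisms ending there are treated by reversing $t$.

Such a morphism is the trace of algebraic surgery on $T=\fib(X_{01}\to X_1)\to X_0$, equipped with a nullhomotopy of the form \cite[\S2.4]{CII}. The spectrum $T$ and its dual are $m$-connective. So $T$ has a finite cell structure with cells of dimensions $m\leq i\leq d-m$. Ordering the cells by dimension factors the morphism into traces of surgeries on single cells.

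The intermediate objects remain $(m+1)$-connective. Cells with $i<d-m$ do not affect this condition. The remaining traces are built from the final object with cells of the dual dimension $m$, so their incoming ends satisfy it too. Hence we may assume that $T$ is a single $i$-cell.

The datum is now a stable $(i-1)$-sphere in the kernel of $N'\to B_U$, with a nullhomotopy of its form. By the Freudenthal theorem it is a point of $\Mp_0(N,N')$, where $N\subset R$ is a collar of $\partial R$ with a trivial $(i-1)$-handle attached. As $i-1\leq(d-1)-m$, Proposition \ref{prop:estimate} lifts this point to $\Em_0(N,N')$.

Attach an $i$-handle to $N'\times[0,1]$ along the embedded sphere. The standard sphere in $N$ bounds a disc in $R\times[0,1]$, so the regular homotopy extends the $\theta$-structure over the handle. As in Proposition \ref{prop:X}, immersion theory then makes the trace an admissible slab.

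The form is natural for the embedding of the trace on $N$ in the trace on $N'$. So the surgery datum of our slab is the prescribed one, except that the nullhomotopy may be changed by an element depending only on the standard trace on $N$. Since the nullhomotopy can be prescribed freely, we can correct for that element in advance.
\end{proof}

Propositions \ref{prop:step1}, \ref{prop:step2} and \ref{prop:real} show that the map defined by the forms $q_J$,
\begin{equation}\label{eq:main}
\lim_U\Omega|E_\bullet(U)|\longrightarrow\lim_U\Omega|\Cob(U)|\simeq\Omega^\infty\mathbf G ,
\end{equation}
is an equivalence. With Proposition \ref{prop:X} this gives $\sE^{\Diff}(M)\simeq\Omega^{\infty+2}\mathbf G$, which is the first part of Theorem \ref{thmD}.

By Proposition \ref{prop:X}, the source of \eqref{eq:main} does not change if $m$ is decreased. So \eqref{eq:main} is an equivalence for every $m$ allowed in section \ref{sec:cob}.

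\section{Concordances}\label{sec:conc}

We now use two consecutive dimensions, $d$ and $d+1$, shown as superscripts. In both we take $m=\lfloor(d-1)/2\rfloor$. In dimension $d+1$, write $D^{d-5}=D^{d-6}\times[0,1]$ and call the last coordinate $s$.

Allow a chain to be non-standard over the face $s=1$, where it should be the product of an interval with an admissible $d$-dimensional chain. Keep the other conditions of admissibility, and let the germs at infinity move this face. We obtain $E^\partial_\bullet$, $X^\partial_\bullet$ and $\sG^\partial_\bullet$, related by a fibre sequence as in \eqref{eq:weiss}. Restriction to the free face gives a sequence
\[
E^{d+1}_\bullet\longrightarrow E^\partial_\bullet\longrightarrow E^d_\bullet ,
\]
and similarly for $X$ and $\sG$.

The proof of Lemma \ref{lem:ends} applies unchanged. It shows that $\Omega^2|B\sG^\partial_\bullet|$ is the group $\sG^\partial_\partial$ of germs fixing both walls, and that its loop space is $C(B_U\times D^{d-4})$. By isotopy extension, $\sG^{d+1}_\partial\to\sG^\partial_\partial\to\sG^d_\partial$ is a fibre sequence.

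\begin{lem}\label{lem:Xd}
The functor $|X^\partial_\bullet(U)|$ is negligible.
\end{lem}

\begin{proof}
We follow Steimle's proof \cite{St} of Genauer's fibre sequence. As in Proposition \ref{prop:X}, pass to compact $\theta$-cobordisms and drop the desuspension in the $t$-direction. We claim that the functor $\partial$ restricting to the free face is a cocartesian and a cartesian fibration.

Let $N$ be an object and $T$ a morphism starting at its free face. Regard a collar $(N\cup T)\times[0,1]$ as a cobordism from $N$ to $N\cup T$ with free face $T$, and extend the $\theta$-structure over it. It belongs to our category, because a pushout of $m$-connected retractive spaces is $m$-connected.

Now take any cobordism starting at $N$ whose free face begins with $T$. It contains such a collar, and the space of choices is contractible. Removing the collar does not change the homotopy type. So our lift of $T$ is cocartesian. Reversing $t$ gives cartesian lifts.

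The transport functors between the fibres of $\partial$ therefore have adjoints, and induce equivalences on classifying spaces. By Quillen's Theorem B, $|X^{d+1}|\to|X^\partial|\to|X^d|$ is a fibre sequence. Now use Proposition \ref{prop:X}.
\end{proof}

It remains to define forms. Extend a chain in $E^\partial_\bullet$ cylindrically in the $s$-direction, and treat $s$ as we treated $t$. That is, use \eqref{eq:form} with supports $J\times J'$, where $J'$ is $\{0\}$, $[0,1]$ or $\{1\}$. The spectra for $J'=\{0\}$ vanish, since the chain is standard there. The result is a chain in the cobordism category of the metabolic Poincar\'e category, whose objects are Poincar\'e objects with a Lagrangian.

For $J'=\{1\}$ we recover the suspension of the forms of the free face. If that face is standard, we recover the forms of the $(d+1)$-dimensional chain. So we have a natural map from $E^{d+1}\to E^\partial\to E^d$ to the sequence of cobordism categories which induces the Bott--Genauer fibre sequence \cite{CII},
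\[
\GW(B_U,\tau\oplus\RR)\longrightarrow A(B_U)\longrightarrow\GW(B_U,\tau).
\]

Apply $\lim_U\Omega^2|-|$. By Proposition \ref{prop:X} and Lemma \ref{lem:Xd}, the sequence of the $E$'s becomes the limit of $\sG^{d+1}_\partial\to\sG^\partial_\partial\to\sG^d_\partial$, so it is a fibre sequence. We thus have a map of fibre sequences. It is an equivalence on fibres and on bases, by \eqref{eq:main} in dimensions $d+1$ and $d$. After looping once more, it is an equivalence on total spaces:
\[
\lim_UC(B_U\times D^{d-4})\simeq\lim_U\Omega^3|E^\partial_\bullet(U)|\simeq\Omega^{\infty+2}\mathbf A .
\]
With Proposition \ref{prop:error}, this proves the first part of Theorem \ref{thmC}.

\section{Connection to the cyclotomic trace}\label{sec:trace}

\begin{proof}[End of the proofs of Theorems \ref{thmC} and \ref{thmD}]
Complete all spectra at $p$; this commutes with limits. Finite parametrised spectra on $B_U$ are finite modules over $\mathbb S[\Omega B_U]$, and this ring has $\pi_0=\ZZ\pi$. By the Dundas--Goodwillie--McCarthy theorem \cite{DGM}, the fibre of $A(B_U)\to TC(B_U)$ is independent of $U$ and is equivalent to $K^{\mathrm{inv}}(\ZZ\pi)$. The poset $\sP$ is contractible, since it has the least element $\varnothing$. So it suffices to show that $TC(B_U)$ is negligible.

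By \cite{BHM} and the norm cofibre sequences, $TC(B_U)$ is naturally built, by limits and extensions, from the spectra $(\Sigma^\infty_+\mathcal LB_U)_{hC_{p^i}}$. Here $\mathcal L$ denotes the free loop space. Evaluation at the roots of unity is an equivariant map $\mathcal LB_U\to B_U^{p^i}$. Its graph provides the section required in Proposition \ref{prop:located}. So each of these spectra is negligible, which proves Theorem \ref{thmC}.

There is a natural fibre sequence $A_{hC_2}\to\GW\to L$, which splits canonically after inverting $2$ \cite{CII}. By the algebraic $\pi$-$\pi$ theorem \cite{CIII}, its last term is $\Sigma^{-d}L^q(\ZZ\pi,w_1)$ for every $U$. For odd $p$, homotopy orbits by $C_2$ form a natural retract, so they commute with the limit. This proves Theorem \ref{thmD}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:chrom}]
Up to a single homotopy group, $K^{\mathrm{inv}}(\ZZ\pi)$ is a module over $K(\ZZ)$. The ring spectrum $K(\ZZ)$ is $K(h)$-acyclic for $h\geq2$ by Mitchell's theorem \cite{Mi}, and hence also $T(h)$-acyclic \cite[2.3]{LMMT}. After inverting $2$, the $L$-theory spectrum is a module over $L^s(\ZZ)[\frac12]\simeq KO[\frac12]$, which is $T(h)$-acyclic too. So in the stated cases the error terms have no $v_h$-periodic homotopy groups.
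\end{proof}

\appendix
\section{Tame functors}

We write $v=\dim V$. Recall that $P_j$ and $\Theta_j$ preserve fibre sequences. For spectrum-valued functors they also preserve colimits.

\begin{lem}\label{lem:tame}
\begin{enumerate}
\item[(a)] Homogeneous functors of positive degree are convergent. Convergent functors are closed under finite limits and extensions.
\item[(b)] Let $F=\lim_rF_r$ be the limit of a tower of convergent functors. Suppose $F(V)\to F_r(V)$ is $(rv-c_r)$-connected, for some constants $c_r$. Then $F$ is convergent, and $\Theta_jF\simeq\Theta_jF_r$ for $r>j$.
\item[(c)] Suppose $Z$ has connected values, $\Omega Z$ is convergent, and $\Theta_j\Omega Z$ is $(j-1)$-connective for all $j$. Then $Z$ is tame.
\item[(d)] Tame spectrum-valued functors are closed under extensions, colimits, smash products, and smash products with connective spectra.
\item[(e)] If $Z$ is a tame space-valued functor, then $\Sigma^\infty Z$ is tame.
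\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is immediate from the definition.

(b) A map which is $((j+1)v-c)$-connected for all $V$ is a $P_j$-equivalence, by the erratum to \cite{W95}. So $P_jF\simeq P_jF_r$ for $r>j$. Hence $\fib(F\to P_jF)$ is the limit of the fibres $\fib(F_r\to P_jF_r)$. Now interchange the limits over $j$ and $r$.

(c) The space $P_0Z$ is connected and has contractible loop space. The fibre of $Z\to\lim_jP_jZ$ is contractible, because $Z$ is connected and the map is an equivalence on loop spaces. Finally $\Theta_jZ=\Sigma\Theta_j\Omega Z$.

(d) If $F$ is tame, then the fibre of $F(V)\to P_jF(V)$ is $(j+1)(v+1)$-connective. This estimate and the connectivity of $\Theta_j$ are preserved by extensions, by colimits, and by smashing with connective spectra.

The smash product of homogeneous functors of degrees $i$ and $j$ is homogeneous of degree $i+j$. Its coefficient is induced from the smash product of the coefficients along $O(i)\times O(j)\subset O(i+j)$. For general smash products, apply (b) to the tower $P_rF\wedge P_rF'$.

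(e) Let $D$ be tame and spectrum-valued. The Goodwillie tower of $\Sigma^\infty\Omega^\infty D$ converges, with layers $(D^{\wedge r})_{h\Sigma_r}$ \cite{G03}. So $\Sigma^\infty\Omega^\infty D$ is tame by (b) and (d). The same argument shows that
\[
D^\flat=\Sigma^{-1}\Sigma^\infty\Omega^\infty\Sigma D
\]
is tame, since its layers are $(S^{r-1}\wedge D^{\wedge r})_{h\Sigma_r}$.

By \cite[8.3]{W95}, $P_jZ$ is the fibre of a map $P_{j-1}Z\to\Omega^\infty\Sigma D_j$, where $D_j$ is the spectrum of the $j$th layer. The target is simply connected, so the Eilenberg--Moore tower converges to $\Sigma^\infty P_jZ$. It starts at $\Sigma^\infty P_{j-1}Z$, and its $r$th layer is $\Sigma^\infty_+P_{j-1}Z\wedge(D_j^\flat)^{\wedge r}$. By (b), (d) and induction on $j$, each $\Sigma^\infty P_jZ$ is tame. The map $Z\to P_jZ$ is $(j+1)(v+1)$-connected, so one more application of (b) finishes the proof.
\end{proof}

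\end{document}
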